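\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sP}{\#{\rm P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Volumes of line bundles need not be periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

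\begin{abstract}
The volume of a line bundle on a projective surface is rational.
The classical examples of irrational volumes in higher dimension are
periods, in the sense of Kontsevich and Zagier. We show that some
big line bundle on a smooth complex projective variety has a volume
which is not a period. In fact, volumes generate a field of infinite
transcendence degree over the field of periods. The proof uses no
conjecture from transcendence theory or complexity theory.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The {\em volume} of a line bundle $L$ on a smooth complex projective
variety $X$ of dimension $n$ is
$$
\vol(L)=\lim_{m\to\infty}\frac{h^0(X,mL)}{m^n/n!}.
$$
If $X$ is a surface and $L$ is big, with Zariski decomposition
$L=P+N$, then $\vol(L)=P^2$ is a rational number. In any dimension,
the volume is rational if the section ring of $L$ is finitely generated.

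Cutkosky found a threefold carrying a line bundle of irrational
volume~\cite{Cu}, \cite[2.3.B]{La}. K\"uronya, Lozovanu and
Maclean~\cite{KLM} proved that volumes form a countable set,
constructed a volume function given by a transcendental formula, and
drew attention to the relation with {\em periods}. These are the
numbers whose real and imaginary parts are absolutely convergent
integrals of rational functions over semi-algebraic sets, all defined
over $\Q$~\cite{KZ}. Borntr\"ager and Nickel~\cite{BN} realized
further algebraic numbers, and $\pi$, as volumes. In all of these
examples the volume is the integral of a polynomial over a slice of the
nef cone of an abelian variety, hence a period. This leads to the
question whether every volume is a period. The answer is negative:

\begin{thm}\label{np}
There exists a big line bundle on a smooth complex projective variety
whose volume is not a period.
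\end{thm}

Allowing quotients or algebraic functions of periods does not help.
Let $\calP\subset\C$ be the field generated by all periods. Our main
result is:

\begin{thm}\label{main}
The volumes of big line bundles on smooth complex projective varieties
generate an extension of $\calP$ of infinite transcendence degree.
\end{thm}

Yoshinaga~\cite{Yo} constructed a computable real number which is not
a period, by bounding the complexity of periods and diagonalizing (see
also~\cite{TZ}). We diagonalize as well. The difficulty is that the
diagonal number must be realized by volumes. The proof has three parts:

(A) Rational linear combinations of volumes include weighted sums over
the integral solutions of a system of polynomial inequalities
(Proposition~\ref{sum}). The system may also contain certain
non-algebraic conditions, which come from automorphisms of K3 surfaces
(Proposition~\ref{test}).

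(B) These conditions give access to the digits of an integer. Hence
volumes can count the inputs accepted by a Turing machine
(Theorem~\ref{count}).

(C) From a period and a precision $5^{-n}$, we obtain a number which
differs from the period at this precision, by counting strings whose
length is polynomial in $\log n$ (Proposition~\ref{avoid}). This is
small enough to be fed into (B).

The use of surface automorphisms which act on a rational curve by
prescribed affine maps goes back to Lesieutre~\cite{Le} and
Dinh--Oguiso~\cite{DO}. The encoding of computations by digit masks
follows Adleman--Manders~\cite{AM} and Jones--Matijasevi\v{c}~\cite{JM}.
The reduction modulo one in (C) is related to the digit extraction
method of~\cite{BBP}. Our varieties have very large dimension, and we
do not know the smallest dimension in which Theorem~\ref{np} holds.

\section{Preliminary}

Varieties are defined over $\C$, and projective bundles parametrize
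quotients. For $x\in\R$, we put $x_+=\max(x,0)$, and $\|x\|$ is the
distance from $x$ to $\Z$. The maximum norm of a vector is denoted
$|\cdot|$. The volume extends to a continuous function on $N^1(X)_\R$,
homogeneous of degree $\dim X$~\cite[2.2.C]{La}.

\begin{defn}
Let $\calV\subset\R$ be the $\Q$-span of all volumes of line bundles on
smooth projective varieties. Let $\calA$ be the class of $\Q$-linear
combinations of functions $u\mapsto\vol(\ell(u))$, where $X$ is smooth
and projective and $\ell\colon\R^d\to N^1(X)_\R$ is an affine map defined
over $\Q$.
\end{defn}

The class $\calA$ is stable under rational affine substitutions. By the
K\"unneth formula, it is stable under products.

\begin{exmp}\label{basic}
(1) Taking $X=\PP^1$ gives $u_+\in\calA$. Hence $\calA$ contains the
polynomials with rational coefficients.

(2) On the square of an elliptic curve, with fibres $F_1,F_2$ and
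diagonal $\Delta$, the class $uF_1+vF_2+w(\Delta-F_1-F_2)$ has volume
$2(uv-w^2)_+$ if $u>0$. Thus $(uv-w^2)_+$ agrees on $\{u>0\}$ with a
function in $\calA$. So does $(w^2-uv)_+=(uv-w^2)_++w^2-uv$.
\end{exmp}

The next lemma rests on the formula for split projective bundles used
in~\cite{KLM}.

\begin{lem}\label{int}
The integral of a function in $\calA$ over a box with rational vertices
belongs to $\calV$.
\end{lem}

\begin{proof}
Triangulate the box and use homogeneity. It is then enough to note that
for line bundles $L_0,\dots,L_d$ on an $n$-fold $X$, the bundle $\calO(1)$
on $\PP(\bigoplus L_i)$ has volume
$$
\frac{(n+d)!}{n!}\int_{t_i\ge0,\ \sum t_i=1}
\vol\Big(\sum t_iL_i\Big)\,dt_1\cdots dt_d .
$$
Indeed, $h^0(\calO(m))$ is the sum of the $h^0(\sum m_iL_i)$ over
$m_i\ge 0$, $\sum m_i=m$. Changing one $m_i$ by $1$ changes such a term
by $O(m^{n-1})$, so after rescaling this sum converges to the integral.
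\end{proof}

Let $\calI\subset\R$ be the set of integrals $\int_{[0,1]^d}f$, where $f$
is real analytic near $[0,1]^d$ and algebraic over $\Q(x_1,\dots,x_d)$.
It is a $\Q$-algebra containing $\pi$. We use the following presentation
of periods.

\begin{thm}\label{ayoub}{\rm(Ayoub~\cite{Ay})}
Every period is of the form $(2\pi i)^{-r}\int_{[0,1]^d}f$, where $r\ge 0$
and $f$ is holomorphic near the closed unit polydisc and algebraic over
$\Q(x_1,\dots,x_d)$.
\end{thm}

Taking real and imaginary parts, we see that $\calP$ is contained in
${\rm Frac}(\calI)(i)$.

A function $h$ on binary strings is in $\sP$ if $h(x)$ is the number of
strings $w$, of a prescribed length polynomial in the length of $x$, such
that $(x,w)$ is accepted by a fixed polynomial time algorithm, the
{\em verifier}. Such strings $w$ are called {\em witnesses}. Integer
arguments are written in binary, unless otherwise stated. The class $\sP$
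contains the non-negative integer functions computable in polynomial time.
It is closed under sums over indices of polynomial length, and under
uniform products of polynomially many factors. See~\cite{AB} for
background on Turing machines and counting.

\section{An auxiliary fivefold}

\begin{defn}
A {\em test} is a pair of sets $\Omega'\subseteq\Omega\subseteq\Z^k$ for
which there exist $g\in\calA$ and $\delta>0$ such that
$$
g(s,sx)=s^5\,{\bf 1}_{\Omega'}(n)
$$
whenever $s>0$, $n\in\Omega$, and $x\in\R^k$ satisfies
$|x-n|\le\delta/(1+|n|)$.
\end{defn}

Let $G$ be the free product of three groups of order two, with generators
$\sigma_1,\sigma_2,\sigma_3$. Its subgroup $\Gamma$ of even words is
freely generated by $a=\sigma_2\sigma_3$ and $b=\sigma_1\sigma_3$. Let $G$
act on $\Z^2$ by
$$
\sigma_1=\begin{pmatrix}1&0\\2&-1\end{pmatrix},\quad
\sigma_2=\begin{pmatrix}1&-2\\0&-1\end{pmatrix},\quad
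\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$
Then $a=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$b=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. By Sanov's
theorem~\cite{Sa}, this identifies $\Gamma$ with the group of matrices in
${\rm SL}_2(\Z)$ whose diagonal entries are $\equiv 1 \bmod 4$ and whose
other entries are even.

Put $v_1=(1,0)$, $v_2=(0,1)$, $v_3=(1,1)$, and use the basis $h_i=v_i^2$ to
identify $\Sym^2\R^2$ with $\R^3$. For $\{i,j,k\}=\{1,2,3\}$ we have
\begin{equation}\label{act}
\sigma_ih_i=2h_j+2h_k-h_i,\qquad \sigma_ih_j=h_j .
\end{equation}
The tensor $h=h_1+h_2+h_3$ is positive definite. Hence $\gamma\in\Gamma$ is
determined by $\gamma h\in\Z^3$, and $\gamma^{-1}$ acts on $\R^3$ with norm
$O(|\gamma h|)$.

\begin{defn}
A {\em marked conic} $(Q,p)$ consists of a rational quadratic form
$Q(x_1,x_2,x_3)$ of rank at least two, in which each $x_i^2$ has a non-zero
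coefficient, and a vector $p\in(\Q^\times)^3$ defining a smooth point of
$\{Q=0\}\subset\PP^2$.
\end{defn}

Let $\sigma_i$ act as the reflection which preserves $Q$ and changes only
$x_i$. Let $C\simeq\PP^1$ be the component of the conic which contains $p$.
It is $\Gamma$-invariant, since in rank two each reflection exchanges the
two lines. We realize this action on a surface of degree $(2,2,2)$
(cf.~\cite{CO} for the general such surface).

\begin{lem}\label{k3}
Let $(Q,p)$ be a marked conic. There exists a projective K3 surface $S$
with an action of $G$, having the following properties:
\begin{itemize}
\item[(1)] $S$ contains $C$, $\Gamma$-equivariantly, and a $(-2)$-curve $R$
which meets $C$ only at $p$, transversally.
\item[(2)] $N^1(S)_\R$ contains the representation $\R^3$ of \eqref{act},
with $h_i$ integral classes.
\item[(3)] The class $N=4R-h$ is $\Gamma$-invariant, $N\cdot R=-11$ and
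$N\cdot C=4$.
\item[(4)] Let $S\to\bar S$ be the contraction of $R$. There is an ample
divisor on $\bar S$ whose pull back $A$ satisfies $A+R=\lambda h+D_0$, with
$\lambda\in\Q$ and $D_0$ a $\Gamma$-invariant rational class.
\end{itemize}
\end{lem}

\begin{proof}
Rescale the coordinates so that $p=(1,1,1)$. Let $V$ be the space of
polynomials of degree at most two in each $x_i$, which vanish on the diagonal
$\Delta$ and have order at least three at the origin. Let
$S_0\subset(\PP^1)^3$ be defined by $Q+f$, with $f\in V$ general.

The space $V$ is symmetric in the variables, and it contains
\begin{gather*}
x_1^jx_2x_3(x_2-x_3)\quad(j=0,1,2),\qquad x_1^jx_2(x_2-x_3)\quad(j=1,2),\\
x_1^j(x_1-x_2)x_2x_3^2\quad(j=0,1).
\end{gather*}
Regard these as forms of degree $(2,2,2)$, and restrict them to a line
$\PP^1\times\{t\}$. They show that the restriction of $V$ has rank three if
$t$ is outside the curve $x_2x_3(x_2-x_3)=0$, and rank at least two for every
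$t\neq 0$. The line over $t=0$ is not contained in $S_0$, since $x_1^2$
occurs in $Q$. By a dimension count, the three projections
$S_0\to\PP^1\times\PP^1$ are finite.

The same forms show that the base locus of $\C Q+V$ is $\Delta$. The
permutations of $(x_1-x_2)x_1x_2x_3^2$ generate the conormal bundle of
$\Delta\setminus 0$. By Bertini's theorem and a dimension count,
$S_0\setminus 0$ is smooth. If $Q$ has rank three, the origin is an $A_1$
point. Otherwise, the kernel of $Q$ is neither an axis nor $\Delta$, so the
cubic part of $f$ does not vanish on it, and the origin is an $A_2$ point.
In both cases the blow-up $S$ of the origin is a K3 surface, and the
exceptional divisor $\Theta$ is the conic $\{Q=0\}$.

The covering involutions $\sigma_i$ of the three projections fix the origin,
and their differentials there are the given reflections. They lift to $S$.
Let $R$ be the strict transform of $\Delta$. This gives (1).

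Let $h_i$ be the pull back of $\calO(1)$ from the $i$-th factor. Then
$h_i^2=0$, $h_i\cdot h_j=2$, $h_i\cdot R=1$ and $h_i\cdot C=0$. The
finiteness of the projections implies \eqref{act}, hence (2). The divisor
$x_2=x_3$ gives $R+\sigma_1R+\Theta\sim h_2+h_3$, and similarly for
$\sigma_2,\sigma_3$. Therefore each $\sigma_i$ fixes $\Theta$ and changes the
sign of $N+2\Theta$. This gives (3). For (4), take $H=mh-\Theta$ ample, and
$A=2H+(H\cdot R)R$.
\end{proof}

\begin{prop}\label{test}
Let $(Q,p)$ and $(Q',p')$ be marked conics, and let $\iota\colon C\to C'$ be
an isomorphism. Then
$$
\Omega'=\{(\gamma h,\gamma'h);\ \iota(\gamma p)=\gamma'p'\}\ \subseteq\
\Omega=\Gamma h\times\Gamma h
$$
is a test.
\end{prop}

\begin{proof}
Let $S,S'$ be given by Lemma~\ref{k3}. Consider the fivefold
$$
M=\PP(\calO(2N)\oplus\calO(2N'))\to S\times S',
$$
with tautological class $\xi$. Let $j\colon C\to C'$ be any isomorphism. Both
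summands have degree $8$ on the graph of $j$. Identifying each of them with
$\calO_{\PP^1}(8)$, we obtain a quotient of their sum, hence a curve
$Z\subset M$ over the graph. Put $e(Z)=1$ if $j(p)=p'$, and $e(Z)=0$
otherwise.

Let $E$ be the exceptional divisor of the blow-up of $M$ in $Z$. For
$x,x'\in\R^3$, put $D=\lambda x+D_0$, $D'=\lambda'x'+D'_0$ and
$$
v_Z(x,x',\beta,\epsilon)=\vol(D+D'+\beta\xi-\epsilon E).
$$
We compute this function for $(x,x')$ near $(h,h)$. By continuity, we may
assume that all classes are rational.

{\em Step 1:} Write $D=\bar D+\mu R$ with $\bar D\cdot R=0$. Then $\bar D$ is
close to $A$, and $\mu$ is close to $1$. The class $\bar N=2N-11R$ is
orthogonal to $R$, so it comes from a line bundle on $\bar S$. We use the same
notation on $S'$. Let
$$
\bar M=\PP(\calO(\bar N)\oplus\calO(\bar N'))\to\bar S\times\bar S',\qquad
\bar L=\bar D+\bar D'+\beta\bar\xi .
$$
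For $i\ge0$ and $m$ divisible, we have
$H^0(S,mD+2iN)=H^0(\bar S,m\bar D+i\bar N)$, because the two divisors differ
by the effective exceptional divisor $(m\mu+11i)R$. Therefore the natural
birational map $M\dashrightarrow\bar M$ identifies the sections of
$m(D+D'+\beta\xi)$ and of $m\bar L$. It is an isomorphism at the generic point
of $Z$, and vanishing orders along $Z$ agree with those along its strict
transform $\bar Z$.

The curve $\bar Z$ corresponds to the image of
$\calO(\bar N)\oplus\calO(\bar N')\to\calO_{\PP^1}(8)$ over the graph of $j$.
The two components of this map vanish to order $11$, at $p$ and $j^{-1}(p')$
respectively, and nowhere else. Hence
$$
\bar\xi\cdot\bar Z=8-11e(Z).
$$

{\em Step 2:} We regard $\bar S$, $\bar S'$ and $\bar M$ as smooth orbifolds.
In the chart $\C^2\to\C^2/\pm1$ at the singular point of $\bar S$, the reduced
preimage of $C$ is a smooth curve, which is a double cover of $C$. Now $\bar Z$
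is a smooth curve in the smooth threefold $\bar M|_{C\times C'}$, and in each
chart the reduced preimage of this threefold is smooth and flat over it. Hence
the preimage $\mathcal Z$ of $\bar Z$ in the latter is a local complete
intersection in the orbifold $\bar M$. It is generically reduced, so the
$k$-th power of its ideal consists of the functions which vanish to order at
least $k$ at its generic points. Thus $v_Z$ is the volume of
$\bar L-\epsilon\bar E$ on the orbifold blow-up of $\mathcal Z$, with
exceptional divisor $\bar E$.

The curves $\mathcal Z$ form two flat families of finite type, according to the
value of $e(Z)$, and their blow-ups commute with base change. Fix a rational
$\beta_0>0$ such that $A+A'+\beta\bar\xi$ is ample for $0<\beta\le2\beta_0$.
Since $-\bar E$ is relatively ample, there exist a neighborhood $U$ of $(h,h)$
and a rational $\epsilon_0>0$, both independent of $Z$, such that
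$\bar L-\epsilon\bar E$ is nef for $(x,x')\in U$,
$\beta\in\{\beta_0,2\beta_0\}$ and $0\le\epsilon\le4\epsilon_0$. In this range,
$$
v_Z=\bar L^5-5\epsilon^4\big(\bar D\cdot C+\bar D'\cdot C'
+\beta(8-11e(Z))\big)-\epsilon^5\bar E^5 .
$$
Consider the finite difference
$$
w_Z(x,x')=\sum_{i=0}^4(-1)^i\binom4i
\big(v_Z(x,x',2\beta_0,i\epsilon_0)-v_Z(x,x',\beta_0,i\epsilon_0)\big).
$$
On $U$, it is the constant $-120\,\epsilon_0^4\beta_0(8-11e(Z))$.

{\em Step 3:} Fix $Z$ over the graph of $\iota$. Since $N,N'$ are invariant,
each $(\gamma,\gamma')\in\Gamma^2$ lifts to an automorphism $\Phi$ of $M$ which
preserves $\xi$ and the splitting. The curve $\Phi^{-1}Z$ is of the above type,
with $j=\gamma'^{-1}\iota\gamma$, and
$w_Z(\gamma x,\gamma'x')=w_{\Phi^{-1}Z}(x,x')$. So on $(\gamma,\gamma')U$, the
function
$$
\frac1{11}\Big(8+\frac{w_Z}{120\,\epsilon_0^4\beta_0}\Big)
$$
equals $1$ if $\iota(\gamma p)=\gamma'p'$, and $0$ otherwise. The set
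$(\gamma,\gamma')U$ contains the ball of radius $\delta/(1+|n|)$ around
$n=(\gamma h,\gamma'h)$, for a fixed $\delta>0$. Finally,
$s^5v_Z(x,x',\beta,\epsilon)$ is the volume of a class which is linear in
$(s,sx,sx')$, for fixed $\beta$ and $\epsilon$. This gives $g\in\calA$.
\end{proof}

\section{Sums over lattice points}

\begin{defn}
A {\em system} is a subset of $\Z^d$ defined by finitely many inequalities
$f(n)\ge0$, with $f\in\Z[n_1,\dots,n_d]$, and finitely many conditions
$n_I\in\Omega'$. Here $n_I$ is a tuple of coordinates,
$\Omega'\subseteq\Omega$ is a test, and we require that the inequalities imply
$n_I\in\Omega$. The system is {\em normalized} if each $f$ is affine or of the
form $\pm(n_j-n_i^2)$.
\end{defn}

Any system can be normalized by adding coordinates which are polynomials in the
old ones. To restrict an integral to the neighborhood of lattice points, we use
the Zariski chambers (cf.~\cite{BKS}) of a rational elliptic surface.

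\begin{lem}\label{comb}
There exists $K(s,y,z,t)\in\calA$ with the following property. Let $s>0$ and
$0\le t\le s/4$, and write $y=sx$, $z=s(x^2-\eta)$. Then
$$
K=s^4(\eta-\|x\|^2)_+^2\,(t/s-\eta)_+ .
$$
In particular, $K=0$ unless $sx^2-t\le z\le sx^2$, and
$$
\int_\R K\,dz=\frac{s^5}{12}\big(t/s-\|x\|^2\big)_+^4 .
$$
\end{lem}

\begin{proof}
Blow up the base points of a general pencil of plane cubics. Let $F$ be the
fibre class, $E_0$ a section, and $\Lambda=\langle F,E_0\rangle^\perp$. For
$v\in\Lambda_\R$, put $\nu(v)=-v^2/2$. The lattice $\Lambda$ is the negative
definite $E_8$, and the curves of negative self-intersection are exactly the
sections, whose classes are $E_v=E_0+v+\nu(v)F$, $v\in\Lambda$
(see~\cite{Sh}). We have $E_v\cdot E_{v'}=\nu(v-v')-1$.

Fix $\alpha\in\Lambda$ with $\nu(\alpha)=1$, and let $D=s(E_0+F)+y\alpha+zF$.
Then
$$
D\cdot F=s,\qquad D^2=s^2(1-2\eta),\qquad D\cdot E_v=s(\nu(v-x\alpha)-\eta).
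$$
Assume $\eta<1/4$, and let $n$ be an integer nearest to $x$. For
$v\ne n\alpha$ we have $\nu(v-x\alpha)\ge1/4$. This is clear for
$v\in\Z\alpha$, and otherwise it holds because the Gram determinant of
$v,\alpha$ is at least $1$.

Put $\mu=(\eta-\|x\|^2)_+$ and $P=D-s\mu E_{n\alpha}$. If $\mu=0$, then $P$ is
non-negative on all sections. If $\mu>0$, then $P\cdot E_{n\alpha}=0$, and for
$v\ne n\alpha$,
$$
P\cdot E_v\ge s\big(\nu(v-x\alpha)-\eta\,\nu(v-n\alpha)\big)\ge0,
$$
since $n\alpha$ is a lattice point nearest to $x\alpha$. As $P^2>0$ and
$P\cdot F>0$, the class $P$ is nef in both cases. It is the positive part of
$D$, so $\vol(D)=D^2+s^2\mu^2$. We take
$$
K=(\vol(D)-D^2)\cdot(s(z+t)-y^2)_+ .
$$
The second factor equals $s^2(t/s-\eta)_+$, and vanishes for $\eta\ge1/4$.
\end{proof}

For integers $T\ge1$ and $\kappa\ge10$, define the positive rational number
$$
W_\kappa(T)=\int_{-1/4}^{1/4}(1-16u^2)^4(2T+u)^{-\kappa}\,du .
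$$
For fixed $\kappa$, it is a rational constant times $T^{-\kappa}(1+O(1/T))$.

\begin{prop}\label{sum}
Let $\Sigma\subset\Z^d$ be a normalized system such that $n_1=|n|\ge1$ for every
$n\in\Sigma$. Then $\sum_{n\in\Sigma}W_\kappa(n_1)\in\calV$ for some integer
$\kappa\ge10$.
\end{prop}

\begin{proof}
Let $\chi(u)=(3u+2)_+-(3u+1)_+$. If $u$ is within $1/3$ of an integer $m$, then
$\chi(u)=1$ for $m\ge0$, and $\chi(u)=0$ for $m<0$. Add a coordinate $n_0$, and
add $\pm(n_0-2n_1)$ to the polynomials $f$ defining $\Sigma$. Let $g_I$ be the
functions attached to the tests.

Fix a small rational $\epsilon>0$. On the box $s,t\in[0,1]$,
$y_i,z_i\in[-1,1]$ $(0\le i\le d)$, put $x_i=y_i/s$ and consider
\begin{multline*}
\Psi=(s-y_0^2)_+\,(s^2-t)_+\,K(s,y_0,z_0,s/16)
\prod_{i=1}^dK(s,y_i,z_i,\epsilon^2t)\\
\times\prod_fs^2\chi(f(x))\prod_Ig_I(s,y_I).
\end{multline*}
By Example~\ref{basic}, $\Psi$ agrees for $s>0$ with a function in $\calA$. So
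its integral belongs to $\calV$, by Lemma~\ref{int}.

Assume that the first line of the product is non-zero. Then $t\le s^2$, and
there are integers $n_i$ such that
$$
|x_0-n_0|\le1/4,\qquad |x_i-n_i|\le\epsilon\sqrt{t/s}\le\epsilon\sqrt s
\quad(i\ge1).
$$
Moreover, $z_i\le1$ implies $|x_i|\le\sqrt{2/s}$. Thus
$|x_i-n_i|(1+|n|)\le4\epsilon$ for $i\ge1$. If $\epsilon$ is small enough, then
$|f(x)-f(n)|\le1/3$ for every $f$, so $\Psi=0$ unless $n$ satisfies all the
inequalities. If it does, the tests apply. Hence the second line of the product
is a fixed power of $s$ if $(n_1,\dots,n_d)\in\Sigma$ and $n_0=2n_1$, and is
zero otherwise.

Conversely, fix such an $n$. If $|x_0-n_0|\le1/4$, $s\le x_0^{-2}$, $t\le s^2$
and $|x_i-n_i|\le\epsilon$ for $i\geq 1$, then $|x_i|\le x_0$. So the $y_i$ and
the supports in the $z_i$ lie inside the box. We integrate over the $z_i$ by
Lemma~\ref{comb}, and then over $x_1,\dots,x_d$ and $t$. The contribution of $n$
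is
$$
c\int_{|x_0-2n_1|\le1/4}\big(1-16\|x_0\|^2\big)^4
\int_0^{x_0^{-2}}s^m(1-sx_0^2)\,ds\,dx_0,
$$
where $c\in\Q_{>0}$ and $m\in\frac12\Z$, $m\ge4$, are independent of $n$. This
is a fixed positive rational multiple of $W_{2m+2}(n_1)$.
\end{proof}

\section{Digits and Turing machines}

\begin{defn}
A subset of $\Z^k$ is {\em admissible} if it is the bijective image of a system
under a coordinate projection, and the dropped coordinates are bounded by a
polynomial in the norm of the remaining ones.
\end{defn}

Admissible sets are stable under products and intersections, and under injective
coordinate projections with such a bound. Polynomial equations and inequalities
define admissible sets. So do congruences to a fixed modulus, hence
$\Gamma\subset\Z^4$ is admissible.

\begin{lem}\label{read}
Let $(Q,p)$ be a marked conic and $\iota\colon C\to\PP^1$ an isomorphism. The set
of $(\gamma,u,v)\in\Gamma\times\Z^2$ such that
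$$
u\equiv0\bmod2,\quad v\equiv1\bmod4,\quad\gcd(u,v)=1,\quad\iota(\gamma p)=u/v
$$
is admissible.
\end{lem}

\begin{proof}
Let $Q'$ be the discriminant form on $\Sym^2\Q^2$, in the basis
$v_2v_3,v_1v_3,v_1v_2$, and let $p'=(2v_1+v_2)^2=(1,4,-1)$. This is a marked
conic, for which $C'=\PP^1$ carries the standard action of $\Gamma$, and $p'$ is
the point $2=a(0)$.

A pair $(u,v)$ satisfies the first three conditions if and only if it is the
second column of some $\gamma'\in\Gamma$. This $\gamma'$ is unique, and
polynomially bounded, if we require its lower left entry $w$ to satisfy $w\ge0$
and $w^2<4v^2$. The last condition reads $\iota(\gamma p)=\gamma'a^{-1}p'$. Since
$\gamma h$ and $\gamma'a^{-1}h$ are polynomials in the matrix entries,
Proposition~\ref{test} applies.
\end{proof}

A {\em mask} is a non-negative integer whose digits in base $5$ are all $0$ or
$1$.

\begin{prop}\label{mask}
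The set $\calB=\{(5^n,z);\ n\ge0,\ z<5^n\mbox{ is a mask}\}$ is admissible.
\end{prop}

\begin{proof}
Let $\deg\colon\Gamma\to\Z$ be the homomorphism with $\deg a=\deg b=1$, and let
$l(\gamma)$ be the length of $\gamma$ as a reduced word in the $\sigma_i$. We have
$\deg(\sigma_i\sigma_j)\le1$, with equality only for $a$ and $b$. Hence
$l(\gamma)\ge2\deg\gamma$, with equality if and only if $\gamma$ is a
{\em positive} word, that is, a product of $a$'s and $b$'s. We use one marked
conic to produce digits, and another one to measure length.

{\em Step 1:} On $\Q^3$ with coordinates $(u,v,w)$, take $Q_1=uv$, the basis
$$
(1,-5,1),\quad(1,-5,0),\quad(1,-1,0),
$$
and $p_1=(1,0,1)$. The coordinates of $p_1$ in this basis are $(1,-5/4,5/4)$, so
we have a marked conic. The reflection in $(1,-\lambda,c)$ is
$$
(u,v,w)\mapsto(v/\lambda,\ \lambda u,\ w+c(v-\lambda u)/\lambda).
$$
On $C=\{v=0\}$, with coordinate $\zeta=w/u$, we obtain
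$$
a(\zeta)=5\zeta,\qquad b(\zeta)=5\zeta+1,\qquad\zeta(p_1)=1 .
$$
For $\gamma\in\Gamma$ and $y,z\in\Z$, impose
\begin{equation}\label{c1}
\zeta(\gamma p_1)=y+z,\qquad\zeta(\gamma ap_1)=5y+z .
\end{equation}
These conditions are admissible, by Lemma~\ref{read} for $\iota=2\zeta$. They say
that $\gamma$ acts by $\zeta\mapsto y\zeta+z$. In particular $y=5^n$, where
$n=\deg\gamma\ge0$. The positive words of degree $n$ correspond bijectively to the
masks $z<5^n$.

{\em Step 2:} Take $Q_2=\sum x_i^2-\frac65\sum_{i<j}x_ix_j$ and $p_2=(1,1,2)$.
Here $\sigma_i$ replaces $x_i$ by $\frac65(x_j+x_k)-x_i$. By induction, after
applying a reduced word of length $l\ge1$ to $p_2$, the coordinate changed last
has $5$-adic norm $5^l$, and the other two have smaller norm. The reflections
belong to ${\rm GL}_3(\Z[1/5])$, so $5^{l(\gamma)}\gamma p_2$ is a primitive
integral vector. The sum of its coordinates is positive. Indeed, $Q_2$ has
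signature $(2,1)$, it is positive definite on the plane $\sum x_i=0$, and the
reflections preserve each half of the real cone $Q_2=0$.

The reflections are congruent to the identity modulo $2$, so the orbit of $p_2$
avoids a $2$-adic neighborhood of the point $[1:2:1]$ of the conic. Choose $\iota$
defined over $\Q$, sending this point to $\infty$. After multiplying $\iota$ by a
power of $2$, we have $\iota(\Gamma p_2)\subset2\Z_2$. By Lemma~\ref{read}, the
condition that an integral vector is proportional to $\gamma p_2$ is then
admissible.

Let $B$ be the bilinear form of $Q_2$. We have $B(p_2,ap_2)\ne0$, since $p_2$ and
$ap_2$ are distinct points of a smooth conic. Introduce $P,P'\in\Z^3$ with
positive coordinate sums, proportional to $\gamma p_2$ and $\gamma ap_2$
respectively, and impose
\begin{equation}\label{c2}
B(P,P')=25y^4B(p_2,ap_2).
\end{equation}
The vectors $P,P'$ are the multiples of the primitive ones by positive integers
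$k,k'$. So \eqref{c2} means that
$$
kk'\,5^{l(\gamma)+l(\gamma a)}=5^{4n+2}.
$$
Since $l(\gamma)\ge2n$ and $l(\gamma a)\ge2n+2$, this holds if and only if
$k=k'=1$ and $\gamma$ is positive. Thus the solutions of \eqref{c1}, \eqref{c2}
project bijectively onto $\calB$. Their coordinates grow at most exponentially
in $n$.
\end{proof}

Let $y$ be a power of $5$, and let $z,z'<y$ be masks. The equation $z+z'=u+2v$ has
a unique solution in masks $u,v<y$, and $v$ is the digitwise product
$z\wedge z'$. The complement of $z$ is $(y-1)/4-z$. Therefore every Boolean
relation imposed digit by digit on a fixed number of masks less than $y$ is
admissible, with $y$ as one of the variables.

\begin{lem}\label{square}
The set $\{(5^w,5^{w^2});\ w\ge1\}$ is admissible.
\end{lem}

\begin{proof}
Let $Y=5^w$ and $H$ be powers of $5$ greater than $1$, and impose
$$
(Y-1)I=H-1,\qquad(5Y-1)J=HY-1,\qquad I\wedge J=1 .
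$$
The first equation says that $H=Y^t$ and $I=\sum_{i<t}5^{wi}$. The second says
that $t+1=k(w+1)$ and $J=\sum_{i<kw}5^{(w+1)i}$, for some $k\ge1$. If $k\ge2$,
both masks have the digit $1$ in position $w(w+1)$. So the third equation holds
exactly when $k=1$, that is, $t=w$.
\end{proof}

For a set $\calL$ of binary strings, let $\#\calL_v$ be the number of its strings
of length $v$. Put $\omega_\kappa(n)=W_\kappa(5^n)$.

\begin{thm}\label{count}
Assume that membership in $\calL$ is decided in time $O(v^3)$, on strings of
length $v$, by a deterministic one-tape Turing machine. Then there exist integers
$c\ge1$, $\kappa\ge10$ such that
$$
\sum_{v\ge1}\#\calL_v\cdot\omega_\kappa(cv^8)\in\calV .
$$
\end{thm}

\begin{proof}
Each term is rational, so we may restrict to $v\ge v_0$. We may assume that the
head starts in cell $0$, never moves to the left of it, and halts within $w-2$
steps, where $w=v^4$. After halting, the configuration stays constant. By
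Lemma~\ref{square}, the triples
$$
V=5^v,\qquad Y=5^w,\qquad H=5^{w^2}\qquad(v\ge v_0)
$$
form an admissible set. Encode the input by a mask $z<V$.

The {\em content} of a cell is its symbol, together with the state of the machine
if the head is there. For each content $\tau$ other than an unoccupied blank,
introduce a mask $Z_\tau<H$. Its digit in position $iw+j$, for $0\le i,j<w$, is
meant to record whether cell $j$ has content $\tau$ at time $i$. We impose three
conditions:
\begin{itemize}
\item[(i)] The positions below $w$ hold the initial configuration.
\item[(ii)] For $w\le k<w^2$, the content in position $k$ is obtained by the
transition rule from those in positions $k-w-1$, $k-w$, $k-w+1$. Position $-1$ is
read as blank.
\item[(iii)] The sum of the $Z_\tau$, over all $\tau$ containing the accepting
state, is positive.
\end{itemize}
Condition (i) is a digitwise relation between $z$, $1$, $(V-1)/4$, $(Y-1)/4$ and
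the $Z_\tau$. Condition (ii) is a digitwise relation between $(H-Y)/4$ and the
masks $Z_\tau$, $YZ_\tau/5$, $YZ_\tau$, $5YZ_\tau$, all less than $5YH$. So the
three conditions are admissible.

By induction on the position, (i) and (ii) have at most one solution. The true
history of the machine is a solution: the rule is correct at the ends of the rows,
since the head never reaches the last cell and never leaves cell $0$ to the left.

We obtain a normalized system whose points correspond bijectively to the strings
in $\calL$ of length $v\ge v_0$, and whose coordinates are bounded by a fixed power
of $H$. By repeated squaring, add the coordinate $n_1=H^c=5^{cv^8}$, where $c$ is a
large power of two. Now apply Proposition~\ref{sum}.
\end{proof}

\section{Periods modulo one}

The integers which approximate a period are too long to be written down in the
time available to us. We only need their residues modulo small primes.

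\begin{defn}
An integer valued function $A$ on binary strings is {\em tame} if there exists
$\hat A\in\sP$ such that $A(x)\equiv\hat A(x,q)\bmod q$, for every $x$ and every
prime $q$.
\end{defn}

A function is tame if its residues are computable in polynomial time. Examples are
$-1$ and $(u,m)\mapsto u^m$. Tame functions inherit the closure properties of
$\sP$ under sums and products.

\begin{lem}\label{binom}
The functions $\binom mj$ and $m!$ are tame.
\end{lem}

\begin{proof}
By Lucas' theorem, $\binom mj$ is congruent modulo $q$ to the product of the
binomial coefficients of the digits in base $q$. For $0\le j\le m\le q-2$ we have
$$
\binom mj\equiv-\sum_{t=1}^{q-1}(1+t)^mt^{-j}\bmod q,
$$
while $\binom{q-1}j\equiv(-1)^j$ for $0\le j<q$. Finally,
$m!=\sum_{j=0}^m(-1)^{m-j}\binom mjj^m$.
\end{proof}

\begin{lem}\label{approx}
For a finite subset of $\calI$, there exist integers $e,d,D\ge2$ with the following
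property. Put $B(k)=e^{D^{k+1}}(D^k+d)!$. For each $P$ in the subset, there is a
tame function $A(k)$, with $k$ written in unary, such that
$$
|P-A(k)/B(k)|\le2^{-2^k}.
$$
Moreover, $A(k)$ is computable in time $2^{O(k)}$.
\end{lem}

\begin{proof}
Write $P=\int_{[0,1]^d}f$, with the same $d$ for every $P$. Near each point of the
cube, $f$ is the first component of an analytic solution $y(x)$ of a square
polynomial system $G(x,y)=0$ over $\Q$, whose Jacobian matrix
$J=\partial G/\partial y$ is invertible along the solution. This is the
Artin--Mazur description of Nash functions~\cite[8.4]{BCR}. Indeed, $f$ defines an
analytic section of the normalization of ${\mathbb A}^d_\Q$ in $\Q(x,f)$. A normal
variety is analytically irreducible at each point, so the normalization is \'etale
along this section, and $f$ is regular there.

Consider Newton's iteration in the division-free form
$$
y'=y-ZG(x,y),\qquad Z'=2Z-ZJ(x,y')Z,
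$$
where $Z$ is a square matrix. This is a polynomial map $Y\mapsto\Phi(x,Y)$ in
$Y=(y,Z)$. If $Y$ is at a small distance $\delta$ from $(y(x),J(x,y(x))^{-1})$,
then $\Phi(x,Y)$ is at distance $O(\delta^2)$. Subdivide the cube into equal small
cubes. On each of them, $k$ iterations from a suitable constant rational vector
$Y_0$ give a polynomial within $2^{-2^k}$ of $f$. Rescale the small cube to
$[0,1]^d$, and call this polynomial $f_k$. Then $P$ is within $2^{-2^k}$ of the
average of the integrals $\int f_k$.

Let $D$ bound the degrees of the maps $\Phi$. Let $e$ be a common multiple of the
numbers of small cubes and of all denominators in the $\Phi$ and $Y_0$. Iterate
$k$ times the integral polynomial map
$$
(t,x,Y)\mapsto\big(et^D,\ et^{D-1}x,\ et^D\Phi(x/t,Y/t)\big),
$$
starting from $(er,ex,erY_0)$. One coordinate of the result is the integral form
$$
\hat f_k(r,x)=e^{E}r^{D^k}f_k(x/r),\qquad E=1+D+\dots+D^k<D^{k+1}.
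$$
The iteration can be done modulo $q$, so $\hat f_k(r,x)$ is tame.

The sum of $\hat f_k(r,x)$ over $x\in\{0,\dots,r-1\}^d$ is a polynomial in $r$ of
degree at most $m=D^k+d$. Its coefficient of $r^m$ is $e^E\int f_k$. Taking the
$m$-th difference, we obtain
$$
e^Em!\int f_k=\sum_{r=0}^m(-1)^{m-r}\binom mr
\sum_{x\in\{0,\dots,r-1\}^d}\hat f_k(r,x).
$$
The indices have $O(k)$ bits, so the right hand side is tame by Lemma~\ref{binom}.
It is computable in time $2^{O(k)}$. Multiply by $e^{D^{k+1}-E}$ and average over
the small cubes.
\end{proof}

\begin{prop}\label{avoid}
Let $\theta\in\R^m$ and $F\in\calI[X_1,\dots,X_m]$ satisfy $F(\theta)=0$ and
$\partial_iF(\theta)\ne0$. Let $\kappa\ge10$, and let ${\bf e}_i$ be the $i$-th unit
vector. Then there exist $h\in\sP$, $\epsilon>0$ and $n_0$ such that
$$
|\theta-r-h(r,n)\,\omega_\kappa(n)\,{\bf e}_i|>\omega_\kappa(n)
$$
for every $n\ge n_0$, and every $r\in\Q^m$ with $|r-\theta|<\epsilon$ whose common
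denominator is at most $n$.
\end{prop}

\begin{proof}
The input $(r,n)$ has length $O(\log n)$. So ``polynomial'' means polynomial in
$\log n$, and we may cut off all algorithms after polynomial time on other inputs.
Put $\omega=\omega_\kappa(n)$ and $\varphi=-\partial_iF(r)$. After changing the sign
of $F$ and choosing $\epsilon$ small, $\varphi$ lies between two positive constants.

{\em Step 1:} Apply Lemma~\ref{approx} to the coefficients of $F$, with the least $k$
such that $2^k\ge3\kappa n$. We obtain
$$
F(r)=A/B+O(\omega),
$$
where $A$ is a tame function of $(r,n)$, and $B$ is the product of $B(k)$ and a fixed
power of the denominator of $r$. We have $B\le2^N$, where $N$ is a fixed power of $n$.
Put
$$
u=\lfloor\sqrt{2N+1}\rfloor,\qquad U=(u!)^{\lceil\log_2(2N+1)\rceil},
$$
and
$$
\beta=U\frac{N!^2}{(2N+1)!}=U\int_0^1t^N(1-t)^Ndt
=\sum_{j=0}^N(-1)^j\binom Nj\frac U{N+1+j}.
$$
Since $\beta\le4^{-N}U$ and $\log U=o(N)$, we have $B\beta\le1$ for large $n$.

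Either $N+1+j$ divides $U$, or it equals $qq'$ for a unique prime $q>u$, and then
$q'\le u$. In the second case, the $j$-th term of $A\beta$ is congruent modulo $\Z$ to
$a_j/q$, for any integer
$$
a_j\equiv(-1)^j\binom NjAUq'^{-1}\bmod q .
$$
By Lemma~\ref{binom}, we may take $a_j$ to be a $\sP$ function of $(r,n,j,q)$. Let
$\calW$ be the set of triples $w$ consisting of such $j$ and $q=q(w)$, and a witness
for $a_j$. We encode these triples by strings of a polynomial length $l\ge\log_2n$.
Membership in $\calW$ is decidable in polynomial time, since primality is~\cite{AKS}.
For every integer $M$, we have
\begin{equation}\label{frac}
MA\beta\equiv\sum_{w\in\calW}\{M/q(w)\}\mod\Z,
\end{equation}
where braces denote the fractional part.

{\em Step 2:} Put $L=2^{l+10}$. We can compute in polynomial time two non-negative
integers $M_1,M_2$ such that $M=M_12^{M_2}$ satisfies
$$
\lambda:=MB\beta\varphi\omega L\in[1-1/L,\,1+1/L].
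$$
Indeed, $(B\beta\varphi\omega L)^{-1}>L^2$ for large $n$, so it is enough to compute
the logarithm of each factor with error $O(L^{-2})$. For factorials, use Stirling's
series, or direct multiplication if the argument is $O(l)$. For $\varphi$, use
Lemma~\ref{approx} with $2^k$ of the order of $l$. For $\omega$, use the asymptotic
formula for $W_\kappa$. The other factors are explicit powers.

The residue of $M$ modulo $q(w)$ is computable in polynomial time. Hence
$$
h(r,n)=\frac L2+\sum_{w\in\calW}\big\lfloor L\{M/q(w)\}\big\rfloor
$$
is a $\sP$ function. We have $h\le2^{l+1}L$. By \eqref{frac},
\begin{equation}\label{half}
\Big\|MA\beta+\frac12-\frac hL\Big\|\le2^{-10}.
\end{equation}

{\em Step 3:} Suppose that $|\theta-r-h\omega{\bf e}_i|\le\omega$. For large $n$ we
have $h^2\omega\le1$, so Taylor's formula at $r$ gives
$$
0=F(\theta)=A/B-\varphi h\omega+O(\omega).
$$
Multiplying by $MB\beta=\lambda/(\varphi\omega L)$, we obtain
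$MA\beta=\lambda h/L+O(1/L)$. Therefore
$$
|MA\beta-h/L|\le2^{-9}+O(1/n).
$$
This contradicts \eqref{half} for large $n$.
\end{proof}

\section{The diagonal argument}

We now combine Theorem~\ref{count} and Proposition~\ref{avoid}. The constants
$c,\kappa$ of Theorem~\ref{count} depend on the machine, so we diagonalize against all
their possible values.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $m\ge1$. A {\em requirement} is a tuple
$$
(i,h,c_1,\kappa_1,\dots,c_m,\kappa_m),
$$
where $1\le i\le m$, $c_\nu\ge1$ and $\kappa_\nu\ge10$ are integers, and $h$ is a $\sP$
function, given by a verifier with explicit polynomial bounds for the witness length and
the running time. Fix a computable sequence in which every requirement occurs infinitely
often.

{\em Step 1:} We construct sets of strings $\calL^1,\dots,\calL^m$ by an algorithm which
works in stages, starting from empty sets and $v_0=2$. At stage $j\geq 1$, it takes the
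$j$-th requirement and computes the vector $r_j\in\Q^m$ with coordinates
$$
r_{j,\nu}=\sum_{v\le v_{j-1}}\#\calL^\nu_v\cdot\omega_{\kappa_\nu}(c_\nu v^8).
$$
It then chooses a power of two $v_j\ge v_{j-1}^2$, puts $n_j=c_iv_j^8$, and prints
$(v_j,i,h,r_j,n_j)$. The number $v_j$ is taken larger than each of the following:
\begin{itemize}
\item[(a)] the common denominator of $r_j$;
\item[(b)] the length of the witnesses for $h(r_j,n_j)$, and a bound for the time which a
fixed universal machine needs to check one of them;
\item[(c)] the total number of steps taken by the algorithm until this printing is
complete.
\end{itemize}
With the earlier stages fixed, the quantities in (b) and (c) grow polynomially in
$\log v_j$. So a suitable $v_j$ is found by trying successive powers of two. The strings
of length $v_j$ in $\calL^i$ are defined to be the witnesses for $h(r_j,n_j)$, padded with
zeros. No other strings are added at this stage. Thus $\#\calL^i_{v_j}=h(r_j,n_j)$.

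To decide whether a string of length $v$ belongs to $\calL^\nu$, run the algorithm for $v$
steps. Reject unless it has printed a tuple with $v_j=v$ and $i=\nu$. If it has, check the
padding and run the verifier. By (b) and (c), this is correct, and takes $O(v\log v)$ steps
on a multi-tape machine. Hence it takes $O(v^3)$ steps on a one-tape machine. By
Theorem~\ref{count}, there exist $c_\nu,\kappa_\nu$ such that
$$
\theta_\nu=\sum_v\#\calL^\nu_v\cdot\omega_{\kappa_\nu}(c_\nu v^8)\in\calV
\qquad(1\le\nu\le m).
$$

{\em Step 2:} Suppose that $\theta_1,\dots,\theta_m$ are algebraically dependent over
$\calP$. By Theorem~\ref{ayoub}, there is a non-zero $F\in\calI[X_1,\dots,X_m]$ with
$F(\theta)=0$. Take $F$ of minimal degree. Then $\partial_iF(\theta)\ne0$ for some $i$. Let
$h$ be given by Proposition~\ref{avoid}, for $\kappa=\kappa_i$.

The requirement $(i,h,c_1,\kappa_1,\dots,c_m,\kappa_m)$ is treated at infinitely many stages
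$j$. Along these stages we have $n_j\to\infty$ and $r_j\to\theta$, and the denominator of
$r_j$ is at most $n_j$. For large $j$ among them,
$$
|\theta-r_j-h(r_j,n_j)\,\omega_{\kappa_i}(n_j)\,{\bf e}_i|
\le\sum_{v\ge v_j^2}2^v5^{-v^8}<\omega_{\kappa_i}(c_iv_j^8)=\omega_{\kappa_i}(n_j).
$$
This contradicts Proposition~\ref{avoid}. Therefore $\calV$ contains $m$ numbers which are
algebraically independent over $\calP$. Since $m$ is arbitrary, and line bundles with
non-zero volume are big, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{np}]
By Theorem~\ref{main}, the volume of some big line bundle lies outside $\calP$.
\end{proof}

\end{document}
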